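\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Nonlinear Maurey extension fails for uniformly convex targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a uniformly convex Banach space of cotype $2$ and a Lipschitz function into it, defined on a subset of $\ell_2$, that has no Lipschitz extension to $\ell_2$. For every $q>2$, this space has an equivalent norm whose modulus of convexity has power type $q$. We also show that cotype $2$ does not improve the H\"older exponent in Ball's extension theorem: for every $q>2$ there is a $q$-uniformly convex space of cotype $2$ into which $\alpha$-H\"older functions extend from subsets of $\ell_2$ if and only if $\alpha\le 2/q$. At the endpoint $q=\infty$ we obtain a space whose dual has type $2$ and for which even uniformly continuous extension fails. The earlier counterexample, due to Kalton, does not have nontrivial type. Our main step is the construction of a type $2$ norm on the functions on a graph of large girth.
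\end{abstract}

\maketitle

\section{Introduction}

For metric spaces $X,Y$, let $\ee(X;Y)\in[1,\infty]$ be the infimum of those $K$ such that every Lipschitz function from a subset of $X$ to $Y$ extends to $X$ with its Lipschitz constant multiplied by at most $K$. The modulus of continuity of $F:X\to Y$ is
$$
\omega_F(t)=\sup\big\{d_Y(F(x),F(y)):\ d_X(x,y)\le t\big\}.
$$
The unit sphere of $\ell_2$ is denoted by $\Sph$. A Banach space is $q$-uniformly convex, respectively $p$-uniformly smooth, if its modulus of convexity has power type $q$, respectively if its modulus of smoothness has power type $p$. Type and cotype are meant in the sense of Rademacher unless stated otherwise.

Maurey's theorem~\cite{Mau74} says that a bounded linear operator from a subspace of a type $2$ space to a cotype $2$ space extends to the whole space. Johnson and Lindenstrauss~\cite{JL84} asked for a version of it for Lipschitz functions. Ball~\cite{Bal92} proved that $\ee(\ell_2;Y)<\infty$ if $Y$ is $2$-uniformly convex, and by~\cite{NPSS06} one may replace $\ell_2$ with any $2$-uniformly smooth space. These hypotheses are stronger than Maurey's. Some strengthening is needed, because Kalton~\cite{Kal12} found a closed subspace $Y$ of $L_1$, hence a space of cotype $2$, with $\ee(\ell_2;Y)=\infty$; see also the analysis in~\cite{MN13}.

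Kalton's space does not have nontrivial type. This cannot be repaired inside $L_1$, since a subspace of $L_1$ of nontrivial type embeds into $L_p$ for some $1<p\le 2$ by~\cite{Ros73}, and then Ball's theorem applies to it. The question that remains is whether cotype $2$ suffices for Lipschitz extension when the target has nontrivial type, or at least when it is uniformly convex. To the best of our knowledge this was open. We show that the answer is negative, even for targets that satisfy every weaker power-type version of Ball's hypothesis.

\begin{theorem}\label{thm:main}
There is a separable uniformly convex Banach space $Y$ of cotype $2$ with $\ee(\ell_2;Y)=\infty$. Moreover, $Y^*$ has type $2$, and for every $q>2$ there is an equivalent norm on $Y$ that is $q$-uniformly convex and $\frac{q}{q-1}$-uniformly smooth.
\end{theorem}

For a prescribed power type of convexity, we determine how much regularity can be lost.

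\begin{theorem}\label{thm:q}
For every $2<q\le\infty$ there are a separable reflexive Banach space $Y_q$ whose dual has type $2$, a subset $A\subseteq\Sph$, and a Lipschitz function $f:A\to Y_q$, such that every $F:\Sph\to Y_q$ that extends $f$ satisfies
\begin{equation}\label{eq:modulus}
\inf_{0<t\le 1}\frac{\omega_F(t)}{t^{2/q}}>0.
\end{equation}
If $q<\infty$, then $Y_q$ is $q$-uniformly convex and $\frac{q}{q-1}$-uniformly smooth.
\end{theorem}

A space whose dual has type $2$ has cotype $2$ and nontrivial type. For $q=\infty$, the conclusion~\eqref{eq:modulus} says that $f$ has no uniformly continuous extension.

For finite $q$ the exponent in~\eqref{eq:modulus} is optimal. To see this, recall the form of Ball's theorem in~\cite[Theorem~1.5 and Corollary~1.13]{MN13}: a $q$-uniformly convex space has metric Markov cotype $q$, and $\ee(X;Y)<\infty$ whenever $X$ has Markov type $q$ and $Y$ is a dual Banach space of metric Markov cotype $q$. If $0<\alpha\le 2/q$, then $\|x-y\|_2^{\alpha q}$ is the square of a Hilbertian metric on $\ell_2$ by~\cite{Sch38}. Since Hilbert space has Markov type $2$, the metric $\|x-y\|_2^\alpha$ has Markov type $q$. On the other hand, the function $f$ of Theorem~\ref{thm:q} is $\alpha$-H\"older for all $0<\alpha\le 1$, as its domain is bounded. This proves:

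\begin{corollary}\label{cor:holder}
Fix $2<q<\infty$ and $0<\alpha\le 1$. Every $\alpha$-H\"older function from a subset of $\ell_2$ to $Y_q$ has an $\alpha$-H\"older extension to $\ell_2$ if and only if $\alpha\le 2/q$. Furthermore, $Y_q$ does not have metric Markov cotype $s$ for any $2\le s<q$.
\end{corollary}

Both theorems follow from a finite statement. In what follows $\gamma_1,\gamma_2,\ldots$ are independent standard Gaussian variables, and $\T(X)$ is the least $T$ such that $\E\|\sum_i\gamma_ix_i\|^2\le T^2\sum_i\|x_i\|^2$ for all finite sequences in the normed space $X$. Up to universal factors, this is the Rademacher type $2$ constant of $X$.\footnote{The notation $a\lesssim b$, or $b\gtrsim a$, means that $a\le Cb$ for a universal constant $C$. The constants in $O(\cdot)$ are universal too. In particular, they do not depend on any of the parameters of the construction.} We will get uniform convexity from Clarkson's inequality with exponent $q\in[2,\infty)$, namely
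\begin{equation}\label{eq:clarkson}
\big(\|x+y\|^q+\|x-y\|^q\big)^{\frac1q}\le 2^{\frac1q}\big(\|x\|^p+\|y\|^p\big)^{\frac1p},\qquad\text{where }\ p=\frac{q}{q-1}.
\end{equation}
It implies $q$-uniform convexity and $p$-uniform smoothness. It passes to subspaces, to duals (by taking adjoints), and to $\ell_2$-sums (by Minkowski's inequality, as $p\le 2\le q$).

\begin{prop}\label{prop:finite}
Fix $2<q\le\infty$, an integer $n\ge 4$, and $0<\lambda\le 1$. There is a finite dimensional normed space $Y$ with $\T(Y^*)\lesssim 1$ that satisfies Clarkson's inequality with every exponent in $[q,\infty)$ and has the following property. There are finite sets $A\subseteq V\subseteq\Sph$ and a function $f:A\to Y$, whose Lipschitz constant and supremum norm are $O(1)$, such that every $F:V\to Y$ that extends $f$ satisfies
\begin{equation}\label{eq:obstruction}
\lambda+\omega_F(\lambda)+\frac{n^{1/q}}{\lambda}\,\omega_F\Big(\sqrt{2/n}\Big)\gtrsim 1.
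\end{equation}
\end{prop}

Section~\ref{sec:extension} contains the proof of Proposition~\ref{prop:finite} and the deduction of the theorems from it. The target is a space of measures on $V$, normed by a small multiple of one norm together with the Euclidean norm of the barycenter, and $f$ sends a point to its Dirac mass. This scheme goes back to Johnson, Lindenstrauss and Schechtman~\cite{JLS86}, and it also underlies~\cite{Kal12,MN13}. There the first norm is total variation, which destroys type. The next proposition supplies the norm that we use instead.

\begin{prop}\label{prop:norm}
Fix an integer $n\ge 4$ and $0<\varepsilon\le 1$. There are a finite $3$-regular graph $(V,E)$, distinct unit vectors $\{v_x\}_{x\in V}$ in a Euclidean space with $|v_x-v_y|\le\sqrt{2/n}$ whenever $x\sim y$, functions $\Phi_{xy}=-\Phi_{yx}\in\R^V$ for $x\sim y$, and norms $\|\cdot\|_Z,\|\cdot\|_H$ on $\R^V$, with the following properties.
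\begin{enumerate}[\rm(i)]
\item $H$ is a Hilbert space, $\T(Z)\lesssim1$, and $\|u\|_\infty\lesssim\|u\|_Z\le\|u\|_H$ for all $u\in\R^V$.
\item $\|\Phi_{xy}\|_Z\lesssim1$ and $\|\Phi_{xy}\|_H\lesssim\sqrt n$ whenever $x\sim y$.
\item Write $k_x(a)=\langle v_x,v_a\rangle$. For some $\frac23\le\kappa\le1$ and all $x\in V$, the function $\Psi_x=\sum_{y\sim x}\Phi_{xy}-\kappa k_x$ satisfies $\Psi_x(x)=0$, $\|\Psi_x\|_Z\lesssim\varepsilon$ and $\|\Psi_x\|_H\lesssim\sqrt n$.
\end{enumerate}
\end{prop}

Thus, up to a small error, the slowly varying kernel $k_x$ is the divergence of a flow that is bounded in a type $2$ space. Proposition~\ref{prop:norm} is proved in Section~\ref{sec:norm}. The graph is a mod $2$ homology cover, placed in a Hamming cube as in Arzhantseva, Guentner and \v{S}pakula~\cite{AGS12}. On subtrees of this graph we get a suitable norm from a theorem of Pisier and Xu~\cite{PX87}, which refines James' construction~\cite{Jam78} of a nonreflexive space of type $2$. The difficulty is that a random sum of functions associated to small subtrees can only be controlled using larger subtrees, so we obtain a sequence of norms rather than a single one. The following lemma, proved in Section~\ref{sec:ladder}, turns finitely many terms of such a sequence into one norm of type $2$.

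\begin{lemma}\label{lem:ladder}
Fix $\ell\in\N$ and $K\ge1$. Let $N_0,\ldots,N_{\ell-1}$ be norms on a finite dimensional Hilbert space $H$ such that for all $0\le j\le\ell-2$ and all finite sequences $(u_i)$ in $H$,
\begin{equation}\label{eq:ladder}
\E\, N_{j+1}\Big(\sum_i\gamma_iu_i\Big)^2\le K^2\sum_iN_j(u_i)^2.
\end{equation}
Then there is a norm $\|\cdot\|_Z$ on $H$ with $\T(Z)\le3K$ and
\begin{equation}\label{eq:upper}
\forall u\in H,\qquad \|u\|_Z\le\min\big\{\|u\|_H,\ N_0(u)+2^{-\ell}\|u\|_H\big\}.
\end{equation}
Moreover, every norm that is at most each of $N_0,\ldots,N_{\ell-1},\|\cdot\|_H$ is at most $2\|\cdot\|_Z$.
\end{lemma}

Two recent works are related in method, though we use no result from them. In~\cite{Sphere26}, local seminorms on tree-like balls of graphs are used to build a superreflexive space whose sphere does not embed uniformly into Hilbert space. In~\cite{OAI26}, an action of the free group on the line is used to show that nontrivial Markov type implies superreflexivity. With~\cite{Jam78}, this shows that type $2$ does not imply Markov type $2$, a possibility that was raised in~\cite[Section~8]{NPSS06}. Our construction shows that this implication fails for uniformly smooth spaces as well; see Remark~\ref{rem:type}.

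\section{Proof of Lemma~\ref{lem:ladder}}\label{sec:ladder}

Set $M_j(u)^2=4^j\big(N_j(u)^2+4^{-\ell}\|u\|_H^2\big)$ for $0\le j\le \ell-1$, and $M_\ell(u)=\|u\|_H$. Define
$$
\|u\|_Z^2=\min\Big\{\sum_{j=0}^\ell M_j(u^j)^2:\ u=u^0+\cdots+u^\ell\Big\}.
$$
The choices $u=u^\ell$ and $u=u^0$ give~\eqref{eq:upper}. If a norm $N$ is at most each of $N_0,\ldots,N_{\ell-1},\|\cdot\|_H$, then
$$
N(u)\le\sum_{j=0}^{\ell-1}2^{-j}M_j(u^j)+M_\ell(u^\ell)
$$
for every decomposition of $u$. So $N(u)\le2\|u\|_Z$ by Cauchy--Schwarz.

To bound $\T(Z)$, take optimal decompositions $u_i=\sum_ju_i^j$ and put $w^j=\sum_i\gamma_iu_i^j$. We decompose $\sum_i\gamma_iu_i$ by placing $w^j$ in position $j+1$ for $j\le\ell-2$, and $w^{\ell-1}+w^\ell$ in position $\ell$. For $j\le\ell-2$, the assumption~\eqref{eq:ladder} and the parallelogram identity in $H$ give
$$
\E\, M_{j+1}(w^j)^2\le4K^2\sum_iM_j(u_i^j)^2.
$$
Since $\|\cdot\|_H^2\le4M_{\ell-1}(\cdot)^2$, we also have
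$$
\E\, M_\ell(w^{\ell-1}+w^\ell)^2\le8\sum_iM_{\ell-1}(u_i^{\ell-1})^2+2\sum_iM_\ell(u_i^\ell)^2.
$$
Adding these estimates yields $\E\|\sum_i\gamma_iu_i\|_Z^2\le8K^2\sum_i\|u_i\|_Z^2$. \qed

\section{Proof of Proposition~\ref{prop:norm}}\label{sec:norm}

Put $\rho=e^{-1/n}$ and $r=8n$. Let $g$ be a large integer. It will be chosen last, and none of the other numerical parameters will depend on it unless this is indicated. By~\cite{ES63} there is a connected $3$-regular graph $B$ of girth at least $g$ with at most $4^g$ vertices. Fix a vertex $o$ of $B$, and identify sets of edges of $B$ with mod $2$ chains. Let $V$ consist of those $x\in\{0,1\}^{E(B)}$ whose mod $2$ boundary equals $o+\pi(x)$ for some vertex $\pi(x)$, which is then unique. Join $x$ to the three chains obtained from it by adding an edge incident to $\pi(x)$. This defines a $3$-regular graph $(V,E)$. Let $d$ be the Hamming metric on $V$.

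For $x,a\in V$, the chain $x+a$ is an edge-disjoint union of cycles and a simple, possibly trivial, path from $\pi(x)$ to $\pi(a)$. We need two consequences of this.

First, if $d(x,a)<g$, then there are no cycles in the union. Conversely, a nonbacktracking walk in $V$ of length $k<g$ projects to a simple path in $B$. So its endpoints are at Hamming distance $k$, and they determine the walk. Hence a ball of radius $R\le g/4$ in $(V,d)$ spans a tree with $O(2^R)$ vertices, on which $d$ is the path metric. Call a subtree of such a ball a \emph{small tree}. A nonempty intersection of two small trees is again a small tree.

Second, $B$ has at most $3^k$ paths of length $k$ that start at $\pi(x)$, and at most $4^g3^k$ cycles of length $k$. As $\rho^{r/2}=e^{-4}<1/24$, every $x\in V$ satisfies
\begin{equation}\label{eq:count}
\sum_{a\in V}\rho^{\frac r2d(x,a)}\le\Big(\sum_{k=0}^\infty\frac{3^k}{24^k}\Big)\exp\Big(\sum_{k=g}^\infty\frac{4^g3^k}{24^k}\Big)\lesssim1.
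\end{equation}

The kernel $\rho^{d(x,a)}$ is positive definite, being a restriction of a tensor power of $\left(\begin{smallmatrix}1&\rho\\ \rho&1\end{smallmatrix}\right)$. So there are distinct unit vectors $v_x$ with
$$
k_x(a)=\langle v_x,v_a\rangle=\rho^{d(x,a)}.
$$
If $x\sim y$, then $|v_x-v_y|^2=2(1-\rho)\le2/n$. Distances and diameters that involve edges will refer to their sets of endpoints. For an oriented edge $e=(x,y)$ and $a\in V$, define
\begin{equation}\label{eq:S}
\sigma_e(a)=d(y,a)-d(x,a)\in\{-1,1\}\qquad\text{and}\qquad S_e(a)=\sigma_e(a)\rho^{d(e,a)}=\frac{k_x(a)-k_y(a)}{1-\rho}.
\end{equation}
The functions $S_e$ will be the main part of the flow $\Phi$. The following lemma controls their iterated random sums.

\begin{lemma}\label{lem:sets}
Given $n\ge4$, $\ell\in\N$ and $\delta>0$, the following holds for all sufficiently large $g$. There are compact sets $P_0,\ldots,P_{\ell-1}\subseteq\R^V$, symmetric about the origin, such that:
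\begin{enumerate}[\rm(a)]
\item There is a universal constant $C$ with $S_e/C\in P_0$ for every oriented edge $e$.
\item $\|u\|_\infty\lesssim1$ for all $j$ and all $u\in P_j$.
\item If $j\le\ell-2$, $u_1,\ldots,u_m\in P_j$ and $\sum_it_i^2\le1$, then $\sum_i\gamma_it_iu_i=u'+u''$, where $u'\in\zeta P_{j+1}$ for a random variable $\zeta\ge0$ with $\E\zeta^2\lesssim1$, and $\E\|u''\|_r^2\le\delta^2$.
\end{enumerate}
\end{lemma}

Here $\|\cdot\|_r$ is the norm of $\ell_r(V)$. We first show how Lemma~\ref{lem:sets} gives the proposition.

\begin{proof}[Deduction of Proposition~\ref{prop:norm} from Lemma~\ref{lem:sets}]
Define
$$
\|u\|_H^2=\min\big\{|w|^2+\|u_0\|_2^2:\ u(a)=\langle w,v_a\rangle+u_0(a)\text{ for all }a\in V\big\}.
$$
This is a quotient of a Hilbertian norm, so it is Hilbertian. It satisfies $\|u\|_\infty\le\sqrt2\|u\|_H$ and $\|u\|_H\le\|u\|_2$. Also $\|k_x\|_H\le1$, and $\|S_e\|_H\le\sqrt{2/(1-\rho)}\lesssim\sqrt n$ by~\eqref{eq:S}.

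Put $h=\lfloor g/8\rfloor$, $\beta=(1+\rho^{-1})/3$ and $\kappa=2-\rho^{-1}$. Then $\beta,\kappa\in[2/3,1]$, since $n\ge4$. For $e=(x,y)$ define
$$
C_e(a)=\sigma_e(a)2^{-d(e,a)}\1_{\{d(e,a)\le h\}}\qquad\text{and}\qquad\Phi_{xy}=S_e-\beta C_e.
$$
For $k\le h$ there are $2^{k+1}$ vertices at distance $k$ from $e$, so $\|C_e\|_H\le\|C_e\|_2\le2$. Therefore $\|\Phi_{xy}\|_H\lesssim\sqrt n$ and $\|\Psi_x\|_H\lesssim\sqrt n$.

We claim that $\Psi_x(a)=0$ if $k=d(x,a)\le h$. When $k=0$ this is the identity $3(1-\beta)=\kappa$. When $k\ge1$, one neighbor of $x$ is closer to $a$ than $x$ is, and two are farther away. Hence
$$
\sum_{y\sim x}\Phi_{xy}(a)=2\big(\rho^k-\beta2^{-k}\big)-\big(\rho^{k-1}-\beta2^{1-k}\big)=\kappa\rho^k.
$$
Since $\rho\ge1/2$, we also have $|\Psi_x(a)|\lesssim\rho^{d(x,a)}$ for all $a\in V$. By~\eqref{eq:count}, it follows that
\begin{equation}\label{eq:tail}
\|\Psi_x\|_r\lesssim\rho^{h/2}.
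\end{equation}

Choose $\ell\in\N$ with $2^{-\ell}\sqrt n\le\varepsilon$, and put $\delta_j=r^{(j-\ell)/2}\le1$ for $0\le j\le\ell-1$. Take $g$ so large that Lemma~\ref{lem:sets} holds with $\delta=\delta_0$, and also $\rho^{h/2}\le\varepsilon\delta_0$. Let $N_j$ be the norm whose unit ball is the convex hull of
\begin{equation}\label{eq:atoms}
P_j\cup\big\{u\in\R^V:\ \|u\|_r\le\delta_j\big\}.
\end{equation}
By (b), we have $\|\cdot\|_\infty\lesssim N_j(\cdot)$.

We next check~\eqref{eq:ladder} with $K\lesssim1$. By homogeneity, it suffices to prove that $\E N_{j+1}(\sum_i\gamma_it_iu_i)^2\lesssim1$ when $N_j(u_i)\le1$ and $\sum_it_i^2=1$. This expectation is convex in each $u_i$, so we may assume that each $u_i$ lies in the set~\eqref{eq:atoms}. The terms with $u_i\in P_j$ contribute $O(1)$ by (c). The sum $w$ of the remaining terms satisfies $\E\|w\|_r^2\le r\delta_j^2=\delta_{j+1}^2$, because $\T(\ell_r)\le\sqrt r$. So it contributes $O(1)$ as well.

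Lemma~\ref{lem:ladder} now provides a norm $\|\cdot\|_Z$ for which (i) holds. By~\eqref{eq:upper} and (a),
$$
\|S_e\|_Z\lesssim1+2^{-\ell}\sqrt n\lesssim1\qquad\text{and}\qquad\|C_e\|_Z\le\|C_e\|_H\le2,
$$
which gives (ii). Finally, \eqref{eq:upper} and~\eqref{eq:tail} give $\|\Psi_x\|_Z\lesssim\rho^{h/2}/\delta_0+2^{-\ell}\sqrt n\lesssim\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sets}]
We use the following case of the theorem of Pisier and Xu~\cite{PX87}; see also~\cite[Chapter~12]{Pis16}. If $\mathsf v_1$ is the space of real sequences with $|z_0|+\sum_{i\ge0}|z_{i+1}-z_i|<\infty$, then the real interpolation space $(\mathsf v_1,\ell_\infty)_{3/4,2}$ has type $2$.

For a finite cyclic sequence $z=(z_i)_{i\in\mathbb Z/m\mathbb Z}$, write $\|z\|_{BV}=\|z\|_\infty+\sum_i|z_{i+1}-z_i|$ and
$$
J(z)^2=\int_0^\infty t^{-\frac32}\Big(\inf_{z=z'+z''}\big(\|z'\|_{BV}+t\|z''\|_\infty\big)\Big)^2\frac{dt}{t}.
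$$
The infimum lies between $\min\{1,t\}\|z\|_\infty$ and $\min\{1,t\}\|z\|_{BV}$, so $\|z\|_\infty\lesssim J(z)\lesssim\|z\|_{BV}$. Continuing $z_0,\ldots,z_{m-1}$ by the constant $z_{m-1}$, and restricting an infinite sequence to its first $m$ terms, are operators of norm $O(1)$ at both ends of the interpolation scale. Consequently $J$ has type $2$ constant $O(1)$, uniformly in $m$. The value of $J$ is unchanged by cyclic rotation. It is also unchanged when a term is repeated, since both repeating and deleting a term are contractions for $\|\cdot\|_{BV}$ and $\|\cdot\|_\infty$.

\smallskip
\emph{A norm on small trees.} Fix a cyclic order of the three edges at each vertex of $V$. Let $\tau$ be a small tree with at least one edge. Its contour is the closed walk that, upon reaching a vertex, leaves it along the next edge of $\tau$ in the cyclic order. The contour traverses every edge of $\tau$ once in each direction. For $u\in\R^V$, let $J_\tau(u)$ be the $J$-norm of the cyclic sequence of values of $u$ along the contour.

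If $e$ is an edge of $\tau$, then $\sigma_e$ equals $1$ on one component of $\tau\smallsetminus e$ and $-1$ on the other. Thus $J_\tau(\sigma_e)\lesssim1$. Attaching a new leaf $b'$ to a vertex $b$ of $\tau$ replaces one occurrence of $b$ in the contour by $b,b',b$. This does not change $J_\tau(u)$ if $u(b')=u(b)$.

Fix an orientation of each edge in $E$. Let $(\xi_a)_{a\in V}$ be a centered Gaussian vector with covariance $\rho^{d(a,b)}$, and for $e=(x,y)$ put $\xi_e=(\xi_x+\xi_y)/(1+\rho)$. Then
\begin{equation}\label{eq:cov}
\E[\xi_e\xi_a]=\rho^{d(e,a)},\qquad1\le\E\xi_e^2\le2,\qquad0\le\E[\xi_e\xi_{e'}]\le2\rho^{d(e,e')}.
\end{equation}
For $c\in\R^E$ write
$$
Uc=\sum_{e\in E}c(e)S_e\qquad\text{and}\qquad G_c=\sum_{e\in E}c(e)\xi_e\sigma_e.
$$
If $c$ is supported on the edges of a small tree $\tau$, define
$$
[c]=\big(\E J_\tau(G_c)^2\big)^{1/2}.
$$
This does not depend on $\tau$. Indeed, for $c\neq0$, each of two such trees is obtained from their intersection by attaching leaves, and $G_c$ is constant across every attached edge.

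On the vectors supported on a fixed small tree $\tau$, the norm $[\,\cdot\,]$ has type $2$ constant $O(1)$, as it is induced from an $L_2$ space of $J$-valued functions. We also have
\begin{equation}\label{eq:local}
\|c\|_\infty\lesssim[c]\lesssim\|c\|_1\qquad\text{and}\qquad\max_{a\in\tau}|Uc(a)|\lesssim[c].
\end{equation}
The first inequality holds because $G_c(x)-G_c(y)=2c(e)\xi_e$ for each edge $e=(x,y)$ of $\tau$. The second is the triangle inequality. The third holds because $Uc(a)=\E[G_c(a)\xi_a]$ by~\eqref{eq:cov}.

\smallskip
\emph{The sets.} For $s\in\N$ put $L_s=\lceil3n\log s\rceil+1$ and $D_s=s(L_s+1)$. Note that $\rho^{L_s}\le s^{-3}$. Only finitely many values of $s$ will be used, all determined by $n,\ell,\delta$, and we assume that $g\ge8(D_s+L_s+1)$ for each of them.

An \emph{$s$-family} is a collection of sets $\Lambda_k\subseteq E$ of total size at most $s$, each of diameter at most $D_s$, and at mutual distances greater than $L_s$. Any set of at most $s$ edges splits into an $s$-family: take the classes of the equivalence relation generated by $d(e,e')\le L_s$. Define
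$$
Q_s=\Big\{U\Big(\sum_kc_k\Big):\ (\Lambda_k)\text{ is an $s$-family},\ \operatorname{supp}c_k\subseteq\Lambda_k,\ \sum_k[c_k]^2\le1\Big\}.
$$
This set is compact and symmetric. We will take $P_j=Q_{s_j}$, where $s_0=1$ and $s_1,s_2,\ldots$ are defined recursively below. Property (a) holds because $S_e=U\1_{\{e\}}$ and $[\1_{\{e\}}]\lesssim1$.

To prove (b), take $u=U(\sum_kc_k)\in Q_s$ and $a\in V$. At most one of the sets $\Lambda_k$ is within distance $L_s/2$ of $a$. That set lies together with $a$ in a small tree, so it contributes $O(1)$ to $|u(a)|$ by~\eqref{eq:local}. The others contribute at most $s\rho^{L_s/2}\max_k\|c_k\|_\infty\lesssim1$ in total.

For (c) we need to merge distant pieces. We claim that if vectors $c_k$ are supported on distinct members of an $s$-family, and all of them are supported on one small tree $\tau$, then
\begin{equation}\label{eq:merge}
\Big[\sum_kc_k\Big]^2\lesssim\sum_k[c_k]^2.
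\end{equation}
Write $c=\sum_kc_k$. Let $\Sigma$ be the covariance matrix of $(\xi_e)_{e\in\operatorname{supp}c}$, and let $\Sigma_0$ be its block diagonal part with respect to the supports of the $c_k$. By~\eqref{eq:cov}, the operator norm of $\Sigma-\Sigma_0$ is at most $2s\rho^{L_s}\le2s^{-2}$. Hence $\Sigma\preceq\Sigma_0+2s^{-2}I$. Increasing the covariance of a centered Gaussian vector does not decrease the expectation of a convex function. Thus, if $G_k'$ are independent and $G_k'$ is distributed as $G_{c_k}$, then
$$
[c]\le\Big(\E J_\tau\Big(\sum_kG_k'\Big)^2\Big)^{\frac12}+\frac{\sqrt2}{s}\sum_{e\in\operatorname{supp}c}|c(e)|J_\tau(\sigma_e)\lesssim\Big(\sum_k[c_k]^2\Big)^{\frac12}+\|c\|_\infty.
$$
The last step applies the type $2$ inequality for $J$ to the independent symmetric vectors $G_k'$. As $\|c\|_\infty\lesssim\max_k[c_k]$, this proves~\eqref{eq:merge}.

\smallskip
\emph{Random sums.} It remains to find, for a given $s=s_j$, an integer $s'=s_{j+1}$ that depends only on $n,s,\delta$ and for which (c) holds. Write $u_i=U(\sum_kc_{ik})$, with associated $s$-family $(\Lambda_{ik})_k$, and define
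$$
\mu(e)=\sum_it_i^2\,\1_{\{e\in\bigcup_k\Lambda_{ik}\}},\qquad\text{so that}\qquad\sum_{e\in E}\mu(e)\le s.
$$
Let $\eta>0$ be a threshold, to be chosen shortly. Call an edge heavy if $\mu(e)>\eta$, and call $\Lambda_{ik}$ heavy if it contains a heavy edge. Let $c_i'$ be the sum of $c_{ik}$ over the heavy $\Lambda_{ik}$, and let $c_i''$ be the sum of the other $c_{ik}$. Put
$$
c'=\sum_i\gamma_it_ic_i',\qquad u'=Uc',\qquad u''=\sum_i\gamma_it_iUc_i''.
$$

We begin with $u''$. Each $c_i''$ has at most $s$ nonzero entries, all of size $O(1)$, and none of them is at a heavy edge. By Cauchy--Schwarz, the variance of the Gaussian variable $u''(a)$ is therefore $O(s\,w(a))$, where
$$
w(a)=\sum_{e:\ \mu(e)\le\eta}\mu(e)\rho^{2d(e,a)}.
$$
The triangle inequality and~\eqref{eq:count} give $\|w\|_{r/4}\lesssim s$. Separating the edges within distance $R$ of $a$ from the rest gives $\|w\|_\infty\lesssim\eta2^R+s\rho^{2R}$, for any $R\in\N$ with $R+1\le g/4$. Hence
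$$
\E\|u''\|_r^2\le\Big(\sum_{a\in V}\E|u''(a)|^r\Big)^{\frac2r}\lesssim rs\|w\|_{r/2}\le rs\sqrt{\|w\|_{r/4}\|w\|_\infty}\lesssim rs^{\frac32}\sqrt{\eta2^R+s\rho^{2R}}.
$$
Choose first $R$ and then $\eta$, depending only on $n,s,\delta$, so that $\E\|u''\|_r^2\le\delta^2$. This imposes one more lower bound on $g$.

We turn to $u'$. There are at most $s/\eta$ heavy edges, and every heavy $\Lambda_{ik}$ lies within distance $D_s$ of one of them. So the union $\Lambda$ of the heavy $\Lambda_{ik}$ has $O(s2^{D_s}/\eta)$ elements. Choose $s'$ to be at least this bound, and so large that $L_{s'}\ge D_s$. Split $\Lambda$ into an $s'$-family $(\Lambda_b')_b$ as above. This family does not depend on the $\gamma_i$. Because $L_{s'}\ge D_s$, each heavy $\Lambda_{ik}$ is contained in a single $\Lambda_b'$.

Set $\zeta^2=\sum_b[c'\1_{\Lambda_b'}]^2$, so that $u'\in\zeta Q_{s'}$. Each $\Lambda_b'$ lies in a small tree. Using the type $2$ inequality for $[\,\cdot\,]$ on that tree, followed by~\eqref{eq:merge}, we conclude that
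\[
\E\zeta^2\lesssim\sum_b\sum_it_i^2\big[c_i'\1_{\Lambda_b'}\big]^2\lesssim\sum_it_i^2\sum_k[c_{ik}]^2\le1.\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{prop:finite}, Theorem~\ref{thm:main} and Theorem~\ref{thm:q}}\label{sec:extension}

\begin{proof}[Deduction of Theorem~\ref{thm:main} and Theorem~\ref{thm:q} from Proposition~\ref{prop:finite}]
Given countably many triples of parameters, let $Y^{(i)},A_i,V_i,f_i$ be the objects provided by Proposition~\ref{prop:finite}. Place the sets $V_i$ in mutually orthogonal subspaces of $\ell_2$, and let $Y$ be the $\ell_2$-sum of the spaces $Y^{(i)}$. Then $Y$ is separable and reflexive, and $Y^*$ has type $2$. Define $f$ on $A=\bigcup_iA_i$ by letting it equal $f_i$ on $A_i$, with values in the $i$'th summand. Points of different sets $A_i$ are at distance $\sqrt2$ and the $f_i$ are uniformly bounded, so $f$ is Lipschitz. If $F:\Sph\to Y$ extends $f$, then its $i$'th coordinate extends $f_i$. Hence $F$ satisfies~\eqref{eq:obstruction} for each of the chosen triples.

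For Theorem~\ref{thm:q}, fix $q$ and use all $n\ge4$ and all $\lambda\in\{1,1/2,1/3,\ldots\}$. If $q<\infty$, then the resulting space $Y_q$ satisfies~\eqref{eq:clarkson}. Suppose that an extension $F$ violates~\eqref{eq:modulus}. As $\omega_F$ is nondecreasing, there are $t_m\to0$ with $\omega_F(t_m)/t_m^{2/q}\to0$. In particular, $\omega_F(\lambda)\to0$ as $\lambda\to0$. For $n_m=\lceil2/t_m^2\rceil$ we have
$$
n_m^{1/q}\omega_F\Big(\sqrt{2/n_m}\Big)\lesssim\frac{\omega_F(t_m)}{t_m^{2/q}}\longrightarrow0.
$$
Thus~\eqref{eq:obstruction} gives $\lambda+\omega_F(\lambda)\gtrsim1$ for each of our values of $\lambda$, which is a contradiction.

For Theorem~\ref{thm:main}, use for each $m\in\N$ the parameters $q_m=2+1/m$ and $\lambda_m=1/m$, together with an integer $n_m\ge4$ so large that $n_m^{1/q_m-1/2}\le m^{-2}$. If $f$ had a $K$-Lipschitz extension, then~\eqref{eq:obstruction} would give $(1+K)/m\gtrsim1$ for all $m$. So $\ee(\ell_2;Y)=\infty$. The space $Y$ satisfies Clarkson's inequality with exponent $3$, so it is uniformly convex. Given $q>2$, all but finitely many summands satisfy~\eqref{eq:clarkson}. The exceptional summands are finite dimensional, and replacing their norms by Euclidean norms gives an equivalent norm on $Y$ that satisfies~\eqref{eq:clarkson}.
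\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Put $\theta=2/q\in[0,1)$. Apply Proposition~\ref{prop:norm} with $\varepsilon$ so small that $\varepsilon^{1-\theta}n^{\theta/2}\le\lambda$. Complexify $H$ as a Hilbert space, and complexify $Z$ by setting $\|u\|_Z=\max_{|z|=1}\|\operatorname{Re}(zu)\|_Z$ for $u\in\C^V$. Let
$$
X=[Z,H]_\theta
$$
be the complex interpolation space, with $X=Z$ if $\theta=0$. The facts about interpolation that we use are in~\cite[Chapters~4 and~5]{BL76}.

Interpolating the operator $(u_i)\mapsto\sum_i\gamma_iu_i$ gives $\T(X)\lesssim1$, and interpolating the identity operator gives $\|u\|_\infty\lesssim\|u\|_X$. Since $\|u\|_X\le\|u\|_Z^{1-\theta}\|u\|_H^\theta$, we have
\begin{equation}\label{eq:X}
\|\Phi_{xy}\|_X\lesssim n^{1/q}\qquad\text{and}\qquad\|\Psi_x\|_X\lesssim\lambda.
\end{equation}
The operator $(u,u')\mapsto(u+u',u-u')$ has norm $1$ from $\ell_1^2(Z)$ to $\ell_\infty^2(Z)$, and norm $\sqrt2$ on $\ell_2^2(H)$. So $X$ satisfies~\eqref{eq:clarkson} if $q<\infty$. Interpolating once more, with the bound from $\ell_1^2(X)$ to $\ell_\infty^2(X)$, gives Clarkson's inequality with every larger exponent. In the same way, Hilbert space satisfies it with every exponent in $[2,\infty)$.

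Identify $X^*$ with $\C^V$ through the pairing $(u,\nu)=\sum_au(a)\nu(a)$. Let $Y$ be $\C^V$ with the norm
$$
\|\nu\|_Y^2=\lambda^2\|\nu\|_{X^*}^2+\Big|\sum_{a\in V}\nu(a)v_a\Big|^2,
$$
where the second term uses the complexified Euclidean norm. Then $Y$ is isometric to a subspace of the $\ell_2$-sum of $X^*$ and a Hilbert space. So it satisfies the required Clarkson inequalities. Its dual is a quotient of the $\ell_2$-sum of $X$ and a Hilbert space, whence $\T(Y^*)\lesssim1$. These properties persist when $Y$ is regarded as a real space.

By the definition of $Y$, we have $\|u\|_{Y^*}\le\|u\|_X/\lambda$ and $\|k_x\|_{Y^*}\le1$. Put $W_x=\sum_{y\sim x}\Phi_{xy}=\kappa k_x+\Psi_x$. From~\eqref{eq:X} and $\Psi_x(x)=0$ we get
\begin{equation}\label{eq:dual}
\|\Phi_{xy}\|_{Y^*}\lesssim\frac{n^{1/q}}{\lambda},\qquad\|W_x\|_{Y^*}\lesssim1,\qquad W_x(x)=\kappa.
\end{equation}

Identify $V$ with $\{v_x\}_{x\in V}\subseteq\Sph$. The point masses satisfy $\|\1_{\{a\}}\|_{X^*}\lesssim1$, because $\|\cdot\|_\infty\lesssim\|\cdot\|_X$. Therefore, for all $a,b\in V$,
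\begin{equation}\label{eq:coarse}
\|\1_{\{a\}}\|_Y\lesssim1\qquad\text{and}\qquad\|\1_{\{a\}}-\1_{\{b\}}\|_Y\lesssim\lambda+|v_a-v_b|.
\end{equation}
Let $A$ be a maximal $\lambda$-separated subset of $V$ in the Euclidean metric, and define $f(a)=\1_{\{a\}}$ for $a\in A$. By~\eqref{eq:coarse}, the Lipschitz constant and the supremum norm of $f$ are $O(1)$.

Suppose that $F:V\to Y$ extends $f$. Every $x\in V$ is within distance $\lambda$ of $A$, so~\eqref{eq:coarse} gives
\begin{equation}\label{eq:close}
\|F(x)-\1_{\{x\}}\|_Y\lesssim\lambda+\omega_F(\lambda).
\end{equation}
Since $\Phi_{xy}=-\Phi_{yx}$, summation by parts yields
$$
\kappa|V|=\sum_{x\in V}\big(W_x,\1_{\{x\}}\big)=\sum_{x\in V}\big(W_x,\1_{\{x\}}-F(x)\big)+\sum_{\{x,y\}\in E}\big(\Phi_{xy},F(x)-F(y)\big).
$$
There are $3|V|/2$ edges, each of Euclidean length at most $\sqrt{2/n}$, and $\kappa\ge2/3$. Bounding the right hand side by~\eqref{eq:dual} and~\eqref{eq:close} gives~\eqref{eq:obstruction}.
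\end{proof}

\begin{remark}\label{rem:type}
Fix $1<p<2$ and put $q=p/(p-1)$. The $\ell_2$-sum over $n\ge4$ of the above spaces $X$, constructed with $g\ge4n$, has type $2$ and is $p$-uniformly smooth. By~\cite{NPSS06} it has Markov type $p$. It does not have Markov type $s$ for any $s>p$.

Indeed, let $u_x=k_x/(1-\rho)\in X$. For an edge $e=(x,y)$, the bounds on $S_e$ in Section~\ref{sec:norm} give $\|u_x-u_y\|_X=\|S_e\|_X\lesssim n^{1/q}$. If $d(x,y)\le n$, then evaluation at $x$ gives
$$
\|u_x-u_y\|_X\gtrsim\frac{1-\rho^{d(x,y)}}{1-\rho}\gtrsim d(x,y).
$$
For $n$ steps, the stationary simple random walk on $V$ behaves as on the $3$-regular tree, so its expected distance from its starting point is at least $n/3$. Markov type $s$ with constant $M$ would therefore imply $n\lesssim Mn^{1/s+1/q}$ for all $n$, which forces $s\le p$.
\end{remark}

\end{document}
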